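# Synchronisation by noise in arbitrarily large volume and the KPZ free energy for the stochastic Ginzburg–Landau equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two-component Ginzburg–Landau equation with space-time white noise of intensity $\varepsilon$ is considered on a circle of length $L$. Its top Lyapunov exponent is shown to be at most $-(1-o(1))(\varepsilon/L+\varepsilon^2/12)$ as $\varepsilon\to0$, uniformly in $L\geq1$, with asymptotic equality for $L=\ell/\varepsilon$. Hence a single noise threshold gives synchronisation by noise on all these circles. The constant is the free energy of the KPZ equation, which appears because the linearised flow is approximated by the multiplicative stochastic heat equation.

**MSC 2020:** 60H15, 37H15, 37L30, 35Q56.

## 1 Introduction

This paper concerns the system
$$(\partial_t-\Delta)u=b(u)+\sqrt{2\varepsilon}\,\xi\qquad\text{on }\mathbb R_{>0}\times\mathbb T_L,\tag{1.1}$$
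where $\mathbb T_L=\mathbb R/L\mathbb Z$, $u$ takes values in $\mathbb R^2=\mathbb C$, $\xi=\xi_1+i\xi_2$ is space-time white noise, and $b=-\nabla V$ is rotationally symmetric. The model case is the sombrero potential $V(u)=\frac14(|u|^2-1)^2$. One says that (1.1) *synchronises* if its weak pull-back attractor in $L^2$ is a single random point. Any two solutions driven by the same noise then approach each other in probability.

No comparison principle is available, and the problem is to determine the sign of the top Lyapunov exponent $\lambda_{\rm top}(\varepsilon,L)$. Gess and Tsatsoulis [GT24] proved negativity for rotationally symmetric potentials with at least three components, small noise and *sufficiently short* circles. Their proof expands the Gibbs measure around the minima of $V$.

If $\varepsilon$ is fixed and $L$ grows, the solution is no longer near a minimum. Its phase decorrelates over distances $1/\varepsilon$. On exponentially long circles there are also places where $u$ is close to $0$ and the linearisation is unstable at a rate of order one. These matter because the top exponent is governed by the most unstable path in space-time. Our main result is that the exponent is nevertheless negative, uniformly in the volume.

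**Theorem 1.1.** *Let Assumption 1.3 hold.*

*(i) For every $\eta>0$ there is $\varepsilon_0>0$ such that for all $\varepsilon\le\varepsilon_0$ and all $L\geq1$,*
$$\lambda_{\rm top}(\varepsilon,L)\le-(1-\eta)\Big(\frac\varepsilon L+\frac{\varepsilon^2}{12}\Big).$$

*(ii) For every $\ell>0$, $\ \lim_{\varepsilon\to0}\varepsilon^{-2}\lambda_{\rm top}(\varepsilon,\ell/\varepsilon)=-\frac1\ell-\frac1{12}$.*

*In particular, $\sup_{L\geq1}\lambda_{\rm top}(\varepsilon,L)=-(1+o(1))\,\varepsilon^2/12$.*

The constants do not depend on the shape of $V$. They are explained by Theorem 2.3: on time scale $\varepsilon^{-2}$ and length scale $\varepsilon^{-1}$, the linearised flow is within $O(\varepsilon^{1/4})$ of the propagator of
$$\partial_tZ=\Delta Z+\sqrt{2\varepsilon}\,Z\tilde\xi,\tag{1.2}$$
where $\tilde\xi$ is a real space-time white noise. The logarithm of $Z$ solves the KPZ equation.

**Theorem 1.2 (Synchronisation by noise).** *For the sombrero potential there is $\varepsilon_0>0$ such that (1.1) synchronises for all $\varepsilon\le\varepsilon_0$ and all $L\geq1$.*

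We treat only two components. We make no claim about nonlinear synchronisation on the whole line.

### 1.1 Motivation and applications

Equation (1.1) is the Langevin dynamics of the $O(2)$ field theory and the amplitude equation of the stochastic Swift–Hohenberg model [BHP05]. As discussed in [GT24], synchronisation is relevant to the variance of extrapolated Langevin samplers. In all these settings one fixes the temperature and lets the volume grow.

A second motivation is the prediction that the logarithm of an infinitesimal perturbation of an extended system behaves as a KPZ interface [PK94, PP98]. Theorem 2.3 proves a weak-noise form of this for (1.1).

### 1.2 Literature

**Synchronisation.** The passage from local stability to synchronisation is due to [FGS17], and was carried out for systems of SPDEs in [GT24], the work closest to ours. Scalar equations can be treated by order preservation [GT20]. Synchronisation in infinite volume is known for $\Phi^4_3$ at high temperature [DHYZ25] and, by an argument that does not use order, for a fractional $\Phi^4_2$ model with a mass gap [DG26]. In our regime the phase is massless. Formal phase reductions for oscillators with common noise appear in [TT06].

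**The stochastic heat equation.** The growth rate of (1.2) on a circle was computed in [BD00] and proved in [BGK22]. Its fractional moments on the line were found in [DT21]. We use both results.

**Methods.** We borrow several standard ideas:

- a dynamically chosen phase [DSSS09], and normal forms;
- Dirichlet form and two-block estimates [GPV88], and spin-wave twists [MS77];
- lattice animals [CGGK93], and fractional moments for polymers [CV06];
- the invariant cone of inertial manifold theory [FST88], and Cartan's estimate for Lyapunov exponents [GS01].

### 1.3 Notation

Functions on $\mathbb T_L$ are regarded as periodic functions on $\mathbb R$. We write $\partial=\partial_x$, $P_t=e^{t\Delta}$, $\langle t\rangle=1+t$ and $B(x,R)=[x-R,x+R]$. The operator norm on $L^2$ is $\|\cdot\|$. Throughout, $\varepsilon$ is small and constants do not depend on $\varepsilon$ or $L$. The symbol $O(\varepsilon^\infty)$ means $O(\varepsilon^k)$ for every $k$.

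A Hölder continuous function $f$ is *$r$-flat* on a set $J$ if $||f|-1|\le r$ on $J$ and $|f(x)-f(y)|\le r$ for $x,y\in J$ with $|x-y|\le1$. By default $J=\mathbb R$. For non-vanishing $u$ we define the isometry
$$\mathcal T_u:L^2(\mathbb T_L;\mathbb R)\to L^2(\mathbb T_L;\mathbb C),\qquad \mathcal T_uf=ifu/|u|.$$

### 1.4 Assumptions and general framework

**Assumption 1.3.** $b(u)=(1-|u|^2)\psi(|u|^2)u$, where $\psi$ is a polynomial, positive on $[0,\infty)$, with $\psi(1)=1$. We normalise $V=0$ on the unit circle.

The sombrero corresponds to $\psi\equiv1$. The assumption gives $V(u)\geq c(|u|-1)^2$ and $Db(u)\le C_*-c|u|^2$.

**Invariant measure.** The Markov semigroup $\mathcal P_t$ of (1.1) is ergodic and symmetric with respect to the Gibbs measure $\nu$. This measure has formal density $e^{-\mathcal H/\varepsilon}$, where $\mathcal H(u)=\int\frac12|\partial u|^2+V(u)$. Precisely, $\nu$ is the Brownian loop measure of variance $\varepsilon$, weighted by $e^{-\int V/\varepsilon}$ and divided by $\operatorname{tr}e^{-L\mathsf A}$, where $\mathsf A=-\frac\varepsilon2\Delta_{\mathbb R^2}+V/\varepsilon$. The Dirichlet form is the closure of $\mathcal E(f)=\varepsilon\int\|\nabla f\|_2^2\,d\nu$ on smooth cylinder functions. See [GT24, Appendix A] and [AR91]. Outside Section 2, $u$ is the stationary solution.

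**Top Lyapunov exponent.** Let $\Phi_{s,t}$ be the propagator of $\partial_th=\Delta h+Db(u)h$. Kato's inequality gives
$$|\Phi_{s,t}h|\le e^{C_*(t-s)}P_{t-s}|h|.\tag{1.3}$$
Put $F(t)=\mathbf E\log\|\Phi_{0,t}\|$. By Kingman's theorem, almost surely,
$$\lambda_{\rm top}=\lim_{t\to\infty}t^{-1}\log\|\Phi_{0,t}\|=\lim_{t\to\infty}F(t)/t=\inf_tF(t)/t.\tag{1.4}$$

### 1.5 Structure of the proof

If $u$ were equal to $e^{i\theta}$, we would have $\partial_t\theta=\Delta\theta+\sqrt{2\varepsilon}\operatorname{Im}(e^{-i\theta}\xi)$, whose linearisation is (1.2). The neglected terms have size $\varepsilon$, whereas the exponent has size $\varepsilon^2$. We therefore remove them up to fourth order in $\sqrt\varepsilon$ by a normal form.

This works where $u$ is flat. On long circles we must also show that no space-time path can follow a defect for long. A configuration that is not flat admits a move which lowers the energy. Such a move bounds the indicator of the defect by the Dirichlet form, and reversibility converts this into a bound along all paths. A fractional moment estimate then gives Theorem 1.1(i).

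For the lower bound in (ii) we must exclude cancellation between long stretches of the flow. We do so by varying the trajectory analytically in a short time window.

### 1.6 Outline

Section 2 derives (1.2), and Section 3 controls the defects. Theorem 1.1 is proved in Section 4 and Theorem 1.2 in Section 5. The appendices collect supremum bounds and facts about (1.2).

## 2 Asymptotic analysis

In this section $\rho=\varepsilon^{0.45}$, and $u(0)$ is deterministic and $\varepsilon^{0.46}$-flat.

### 2.1 A moving frame

Let $\theta(0)=P_1\vartheta$, where $\vartheta$ is a continuous argument of $u(0)$ on $\mathbb R$, and solve
$$\partial_t\theta=\Delta\theta+2\operatorname{Im}(e^{-i\theta}u).$$
The solution is global, adapted and of class $C^{1,2}$. Set
$$w=w_1+iw_2=e^{-i\theta}u-1,\quad q=\partial\theta,\quad p=\partial q,\quad X=(q,p,w),\quad\zeta=\zeta_1+i\zeta_2=e^{-i\theta}\xi.$$
Then $X$ is periodic, $\|X_0\|_\infty\lesssim\varepsilon^{0.46}$, and $\zeta$ is a white noise by Lévy's theorem. The product rule gives
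$$\partial_tw=(\Delta-2)w+\mathcal B(X)+\sqrt{2\varepsilon}\,\zeta,\qquad \mathcal B(X)=2i\partial(qw)-2ipw-q^2(1+w)+N(w),\tag{2.1}$$
where $N(w)=b(1+w)-2iw_2(1+w)+2w$. The polynomial $N$ vanishes to second order. Its real part is even in $w_2$. Its imaginary part is odd in $w_2$, with quadratic term $-4w_1w_2$. Moreover,
$$(\partial_t-\Delta)(\theta+w_2)=\operatorname{Im}\mathcal B(X)+\sqrt{2\varepsilon}\,\zeta_2.\tag{2.2}$$

Identifying a complex function $f$ with $(0,0,f)$, we have
$$X_t=S_tX_0+\int_0^tS_{t-s}\big(\mathcal B(X_s)\,ds+\sqrt{2\varepsilon}\,\zeta(ds)\big),\tag{2.3}$$
$$S_tX=\big(P_tq+(1-e^{-2t})\partial P_tw_2,\ \ P_tp+(1-e^{-2t})\partial^2P_tw_2,\ \ e^{-2t}P_tw\big).$$

A dot denotes the derivative with respect to $u(0)$ in a smooth direction $h$, with $\theta(0)$ held fixed. Thus $\dot\theta_0=0$, $\dot w_0=e^{-i\theta_0}h$, and
$$\Phi_{0,t}h=e^{i\theta}\big(\dot w+i\dot\theta(1+w)\big).\tag{2.4}$$
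The product rule shows that the dotted quantities satisfy (2.1)–(2.3) differentiated formally, with $\dot\zeta=-i\dot\theta\zeta$.

### 2.2 A normal form

A *monomial of degree $m+2j$* is a map
$$F(X)(x)=\varepsilon^j\int_{\mathbb R^m}\prod_{k=1}^mX^{(k)}(x+y_k)\,\mu(dy),\qquad X^{(k)}\in\{q,p,w_1,w_2\},$$
defined on periodic $X$ with $p=\partial q$. The signed measure $\mu$ may depend on $\varepsilon$ and $L$, but must satisfy $\int e^{\varepsilon\max|y_k|}|\mu|(dy)\lesssim1$. A *polynomial* is a finite sum of monomials. A monomial is called

- *short range* if $\int e^{\max|y_k|/2}|\mu|(dy)\lesssim1$;
- *odd* if the total number of factors $q,p,w_2$ is odd;
- *removable* if it has a factor $w_1$ or $w_2$, or three factors $p$.

For removable $F$ define
$$U_F=\int_0^{\varepsilon^{-2}}\!F(S_tX)\,dt,\qquad\mathcal RF=\int_0^{\varepsilon^{-2}}\!DF(S_tX)S_t\mathcal B(X)\,dt,$$
$$\mathcal IF=\varepsilon\int_0^{\varepsilon^{-2}}\sum_eD^2F(S_tX)(S_te,S_te)\,dt,$$
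where $e$ runs over an orthonormal basis of $L^2(\mathbb T_L;\mathbb R^2)$. Put $\mathcal LU_F=-F+\mathcal RF+\mathcal IF+F\circ S_{\varepsilon^{-2}}$.

**Lemma 2.1.** *Let $F$ be removable of degree $n$. Then $U_F$, $\mathcal RF$, $\mathcal IF$ and $F\circ S_{\varepsilon^{-2}}$ are polynomials of degrees at least $n$, $n+1$, $n$ and $6$. They are odd if $F$ is. The first three are short range if $F$ is short range and has at most three factors, one of which is $w_1$ or $w_2$. In the sense of distributions,*
$$\partial_tU_F(X)=\mathcal LU_F(X)+\sqrt{2\varepsilon}\,DU_F(X)\zeta,\tag{2.5}$$
*and the dotted version of this identity also holds.*

*Proof.* Let $t\le\varepsilon^{-2}$. The $q$-, $p$- and $w$-components of $S_t$ are convolutions with measures of weighted mass $O(1)$, $O(\langle t\rangle^{-1/2})$ and $O(e^{-2t})$. For the second bound we write $P_tp=\partial P_tq$ when $t>1$. Hence the measures in $F(S_tX)$ have mass $O(\langle t\rangle^{-3/2})$.

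The derivative in $\mathcal B$ costs at most a factor $1+t^{-1/2}$. So does the sum over $e$, which replaces two factors by the $L^2(\mathbb T_L)$ product of two kernels. Thus all the integrals converge. The weight $e^{|y|/2}$ costs $O(e^{t/3})$ per factor, which proves the short range assertion. Oddness is preserved because $S_t$ does not mix $w_1$ with $(q,p,w_2)$, $\operatorname{Re}\mathcal B$ is even, and $\operatorname{Im}\mathcal B$ is odd.

For $t>0$, the process $s\mapsto S_tX_s$ is a semimartingale with values in smooth functions. Apply Itô's formula to $F(S_tX_s)$. The linear part of the drift contributes $\partial_tF(S_tX_s)$, so integration in $t$ gives (2.5). The same computation applies to $DF(S_tX_s)S_t\dot X_s$. Apart from the formal derivative of (2.5), it produces the cross variation
$$2\varepsilon\sum_eD^2F\big(S_te,S_t(-i\dot\theta e)\big).$$
This vanishes because $D^2F$ is symmetric and multiplication by $-i\dot\theta$ is antisymmetric. ∎

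**Lemma 2.2.** *There are polynomials $U,U',F_3,F_5$ of degrees at least $2,2,3,5$ such that $\Psi=\theta+w_2+U(X)+\partial U'(X)$ satisfies*
$$(\partial_t-\Delta)\Psi=-\Delta(U+\partial U')+\partial F_3+F_5+\sqrt{2\varepsilon}\,\big(\zeta_2+DU\zeta+\partial(DU'\zeta)\big),\tag{2.6}$$
*and $\dot\Psi$ satisfies the dotted version of (2.6).*

*Proof.* Write $F\sim F'$ if $F-F'=-\mathcal LU-\partial\mathcal LU'+\partial F_3+F_5$, where $U,U'$ are sums of terms $U_G$ with $G$ of degree at least $2$, and $F_3,F_5$ have degrees at least $3,5$. By (2.2) and Lemma 2.1 it suffices to prove $\operatorname{Im}\mathcal B\sim0$. For removable $F$ of degree at least $2$,
$$F\sim\mathcal RF+\mathcal IF.\tag{2.7}$$

*Step 1: degrees two and four.* An odd monomial of even degree contains $w_1$, so it is removable. If it has two factors, then $\mathcal IF=0$. Applying (2.7) twice therefore shows that $F\sim0$ for every odd $F$ of degree at least $4$. Also $\partial(qw_1)\sim\partial\mathcal R(qw_1)\sim0$.

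Let $N_2=-2pw_1-4w_1w_2$. Since $N_2\sim\mathcal RN_2$, we obtain $\operatorname{Im}\mathcal B\sim N_3$, where $N_3$ is the part of degree $3$ of $\mathcal RN_2-q^2w_2+\operatorname{Im}N$. This polynomial is odd and short range. Its only term without a factor $w_1$ or $w_2$ arises by inserting $-q^2$ for $w_1$ in $-2pw_1$. That term is
$$Q=2\int_0^{\varepsilon^{-2}}e^{-2t}\,(P_tp)\,P_t(q^2)\,dt.$$

*Step 2: $N_3-Q\sim0$.* By (2.7) and Step 1,
$$N_3-Q\sim\mathcal I(N_3-Q)=\varepsilon(\mu_1*q+\mu_2*p+\mu_3*w_2)$$
with short range measures $\mu_k$. The last term is $\sim0$ by (2.7) and Step 1. The middle term equals $\partial(\varepsilon\mu_2*q)$.

For the first term, let $\check X(x)=(-q,p,w)(-x)$. The semigroup $S_t$ commutes with this reflection. Each of $\mathcal B,N_2,N_3,Q$, and hence also $\mathcal I(N_3-Q)$, satisfies $F(\check X)(x)=F(X)(-x)$. Taking $X=(1,0,0)$ gives $\mu_1(\mathbb R)=0$. Now use
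$$f(x+y)-f(x)=\partial\int_0^yf(x+z)\,dz\tag{2.8}$$
to write $\varepsilon\mu_1*q$ in the form $\partial F_3$.

*Step 3: $Q\sim0$.* By (2.8) we may shift the base point to the position of $q^2$. With $G=(1-\Delta)^{-1}=2\int_0^\infty e^{-2t}P_{2t}\,dt$, this gives $Q\sim q^2Gp$; the tail $t>\varepsilon^{-2}$ goes into $F_5$. Put $v=Gq$, so that $q=v-v''$. Then
$$q^2v'=\partial\big(\tfrac13v^3-vv'^2\big)+v'^3+v'v''^2.$$
Hence $Q\sim Q':=(Gp)^3+(Gp)(\partial Gp)^2$. Both $G$ and $\partial G$ have exponentially decaying bounded kernels. Thus $Q'$ has three factors $p$, and $Q'\sim\mathcal IQ'$.

In $\mathcal IQ'$, the contracted pair contributes $O((1+t^{-1/2})\langle t\rangle^{-2})$. The remaining factor is the $p$-component of $S_tX$, which is the derivative of its $q$-component. So $\mathcal IQ'$ has the form $\partial F_3$. ∎

### 2.3 Approximation of the linearisation

**Theorem 2.3.** *Fix $t_*\geq1$ and $m\geq2$. Suppose that*
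$$1\le L\le\varepsilon^{-3},\qquad t_*^{-1}\le\frac T{\min(L/\varepsilon,\varepsilon^{-2})}\le t_*.$$
*Let $I\subset\mathbb T_L$ be an arc of length at most $t_*/\varepsilon$, possibly the whole circle, and let $\omega=e^{\varepsilon\operatorname{dist}(\cdot,I)}$. Let $Z_t$ be the propagator of (1.2) with $\tilde\xi=-\zeta_1$. Then the event $\mathcal G=\{\sup_{t\le T}\|X_t\|_\infty<\rho\}$ has probability $1-O(\varepsilon^\infty)$, and*
$$\mathbf E\Big[\mathbf 1_{\mathcal G}\big\|\omega\big(\Phi_{0,T}-\mathcal T_{u(T)}Z_T\mathcal T_{u(0)}^*\big)\mathbf 1_I\big\|^m\Big]^{1/m}\lesssim\varepsilon^{1/4},\qquad\mathbf E\|\omega Z_T\mathbf 1_I\|^m\lesssim1.$$
*The bounds are uniform over $\varepsilon^{0.46}$-flat initial data.*

*Proof.* Put
$$g(t)=t^{-1/2}+L^{-1},\quad k(t)=t^{-1/2}\langle t\rangle^{-1/2},\quad a(t)=g(t)^{1/2}(\rho+\langle t\rangle^{-1/2}),\quad\mathsf l=\log(1/\varepsilon).$$
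The hypotheses give $\varepsilon^{-1}\lesssim T\lesssim\varepsilon^{-2}$, $\varepsilon\int_0^Tg\asymp1$ and $|I|g(T)\lesssim1$. Splitting time convolutions at $t/2$, we find for $t\le T$ and $\beta\in\{0,\frac12\}$
$$k*a\lesssim\mathsf l\,a,\qquad\langle\cdot\rangle^{-\beta}*a\lesssim\langle t\rangle^{1-\beta}a,\qquad(g/\langle\cdot\rangle)*g\lesssim\mathsf l\,g,\qquad\varepsilon\,g*g\lesssim g.\tag{2.9}$$

For $t\lesssim\varepsilon^{-2}$, the kernel of $\partial^jP_t$ on $\mathbb T_L$, weighted by $e^{\varepsilon|\cdot|}$, has $L^1$ norm $O(t^{-j/2})$ and squared $L^2$ norm $O(t^{-j}g(t))$. Consider the Duhamel formulae for $w$, $p$ and $\partial P_1\Psi$ given by (2.3) and (2.6). They have two properties.

- **(a)** Each drift term is a polynomial of degree at least $2$ convolved with a kernel of $L^1$ norm $O(k)$. The exception is $F_5$, whose kernel has norm $O(k/\varepsilon)$. Since $\rho^3\le\varepsilon$, it obeys the same estimates as the other terms.
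- **(b)** The kernels acting on the noise have squared $L^2$ norm $O(g/\langle\cdot\rangle)$.

We recover $q$ from
$$q=\partial P_1\Psi-\int_0^1\partial P_sp\,ds-\partial P_1(w_2+U+\partial U').\tag{2.10}$$
Polynomials are always estimated for fixed translations $y$ and then integrated against $|\mu|$. Let $\sigma$ be the first time at which $\|X\|_\infty=\rho$.

*Step 1: the event $\mathcal G$.* Stop the integrands of the stochastic integrals at $\sigma$. By (b), the Burkholder–Davis–Gundy inequality and Kolmogorov's criterion, their suprema over a unit space-time box are $O(\sqrt{\varepsilon\mathsf l})$ in every $L^n(\Omega)$. There are polynomially many boxes. So these integrals are bounded by $\varepsilon^{0.46}$ with probability $1-O(\varepsilon^\infty)$. On that event, (a) and (2.10) give $\|X_t\|_\infty\lesssim\varepsilon^{0.46}+\rho^2\mathsf l=o(\rho)$ for $t\le T\wedge\sigma$. Hence $\sigma>T$.

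*Step 2: the bound on $\dot X$.* For a field $Y_t$ depending linearly on $h$, let
$$[Y_t]=\Big\|\mathbf 1_{t<\sigma}\Big(|I|^{-1}\sum_h\|\omega Y_t\|_2^2\Big)^{1/2}\Big\|_{L^m(\Omega)},$$
where $h$ runs over a smooth orthonormal basis of $L^2(I;\mathbb R^2)$. We use three rules.

- For a bounded multiplier $c$, $\ [\partial^jP_t(ch)]\lesssim t^{-j/2}g(t)^{1/2}\|c\|_\infty$.
- If $F$ has degree at least $n$, then $[DF(X)\dot X]\lesssim\rho^{n-1}[\dot X]$.
- By the Burkholder–Davis–Gundy inequality in Hilbert space,
$$\Big[\int_0^t\kappa_{t-s}*(Y_s\zeta(ds))\Big]^2\lesssim\int_0^t\|e^{\varepsilon|\cdot|}\kappa_{t-s}\|_2^2\,[Y_s]^2ds.$$

Let $K_1=\sup_{t\le T}[\dot X_t]/a(t)$ and $K_2=\sup_{t\le T}[\dot\theta_t]/g(t)^{1/2}$. For fixed $\varepsilon$ both are finite, by Gronwall's lemma applied to the dotted form of (2.3).

The noise term in the equation for $\dot\Psi$ is $\sqrt{2\varepsilon}$ times
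$$-\dot\theta\zeta_1+D^2U(\dot X,\zeta)+DU(-i\dot\theta\zeta)+\partial\big(D^2U'(\dot X,\zeta)+DU'(-i\dot\theta\zeta)\big).\tag{2.11}$$
All terms after the first have coefficients of norm $O([\dot X]+\rho[\dot\theta])$.

In the Duhamel formulae for $\dot w$, $\dot p$ and $\partial P_1\dot\Psi$, the initial terms are $O(a)$. By (a) and (2.9) the drift terms are $O(\rho\mathsf lK_1a)$. By (b) and (2.9) the noise terms are $O(\sqrt{\varepsilon\mathsf l}\,(K_1+K_2)g^{1/2})$. Since $\sqrt{\varepsilon\mathsf l}=o(\rho)$, (2.10) yields
$$K_1\le C+o(1)(K_1+K_2).\tag{2.12}$$

*Step 3: comparison with (1.2).* Let $z_t=Z_t\mathcal T_{u(0)}^*h$. The resolvent kernel of $C\varepsilon g$ is $O(\varepsilon g)$ on $[0,T]$, as one sees by rescaling time by $T$. Gronwall's lemma therefore gives $[z_t]\lesssim g(t)^{1/2}$, even without the indicator. This proves the bound on $Z_T$. With (2.9) it also gives $[(P_1-1)z_t]\lesssim a(t)$.

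Set $e(t)=[\dot\theta_t-z_t]$ and $K=1+K_1+\varepsilon^{1/5}K_2$. Write
$$\dot\theta-z=(\dot\theta-P_1\dot\Psi)+(P_1-1)z+P_1(\dot\Psi-z).$$
As in (2.10), the first term is $O([\dot X])$. For the third we use Duhamel's formula. The initial term is $O(\rho g^{1/2})$. By (2.6) and (2.9), the drift is at most
$$CK_1\big(\rho\mathsf l+\rho^2\langle t\rangle^{1/2}+\rho^4\langle t\rangle\big)a(t)\lesssim K_1\varepsilon^{1/4}g(t)^{1/2},$$
the largest contribution being $\rho^5\varepsilon^{-2}=\varepsilon^{1/4}$. The noise term is (2.11) with $-\dot\theta\zeta_1$ replaced by $-(\dot\theta-z)\zeta_1$. Therefore
$$e(t)^2\lesssim K^2g(t)\big(\varepsilon^{1/2}+\langle t\rangle^{-1}\big)+\varepsilon\,(g*e^2)(t).$$
Gronwall's lemma and (2.9) remove the last term. In particular $K_2\lesssim K$, which together with (2.12) gives $K_1+K_2\lesssim1$.

It follows that $e(T)+[\dot X_T]+\rho[\dot\theta_T]\lesssim\varepsilon^{1/4}g(T)^{1/2}$. We conclude by (2.4), since $|I|g(T)\lesssim1$ and the Hilbert–Schmidt norm dominates the operator norm. ∎

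## 3 Sparseness of defects

### 3.1 Estimates on the Gibbs measure

**Lemma 3.1.** *For $L\geq1$ and $r\le1$, $\ \nu(u\text{ is not }r\text{-flat})\le CL\varepsilon^{-1}e^{-cr^2/\varepsilon}$.*

*Proof.* Consider the event that, on $[0,\frac12]$, either $u$ oscillates by more than $r/4$ or $||u|-1|>r$ somewhere. Let $\mathsf K$ be the Feynman–Kac kernel of $e^{-\mathsf A/2}$ restricted to this event. If the oscillation is at most $r/4$, then $V(u)\geq cr^2$ on the whole interval. Schur's test therefore gives $\|\mathsf K\|\le Ce^{-cr^2/\varepsilon}$.

The lowest eigenvalue $E_0$ of $\mathsf A$ is $O(1)$, by testing with a function of $(|u|-1)/\sqrt\varepsilon$. The Golden–Thompson inequality gives $\operatorname{tr}e^{-\mathsf A/2}\le C/\varepsilon$. So the event has probability
$$\frac{\operatorname{tr}(\mathsf Ke^{-(L-1/2)\mathsf A})}{\operatorname{tr}e^{-L\mathsf A}}\le\|\mathsf K\|\,e^{E_0}\operatorname{tr}e^{-\mathsf A/2}.$$
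A union bound over $O(L)$ intervals finishes the proof. ∎

For smooth periodic $\varphi$, define the current $J_u(\varphi)=\int\varphi\operatorname{Im}(\bar u\,du)$, an Itô integral in space. Let $\phi'=\varphi$. By Girsanov's theorem, $u\mapsto e^{i\phi}u$ maps the loop measure weighted by
$$\exp\Big(-\frac1\varepsilon\Big(J_u(\varphi)+\frac12\int\varphi^2|u|^2\Big)\Big)\tag{3.1}$$
to the analogous measure on paths with $u(L)=e^{i\int\varphi}u(0)$. Hence the $\nu$-mean of (3.1) is $\operatorname{tr}(e^{-L\mathsf A}\mathsf U)/\operatorname{tr}e^{-L\mathsf A}\le1$, where $\mathsf U$ is the unitary operator of a rotation. Applying this to multiples of $\varphi$ gives
$$\nu\Big(|J_u(\varphi)|>r,\ \int\varphi^2|u|^2\le m\Big)\le2e^{-r^2/(2\varepsilon m)}.\tag{3.2}$$

A *move* is a family $\Gamma_s$, $s\in[0,1]$, of one of two types: $\Gamma_su=u+se$ with $e\in H^1$, or $\Gamma_su=e^{is\phi}u$ with $\phi$ smooth and periodic. The energy difference $\delta\mathcal H(s)=\mathcal H(\Gamma_su)-\mathcal H(u)$ is defined by expanding the square. For the second type it equals $sJ_u(\phi')+\frac{s^2}2\int\phi'^2|u|^2$. The Cameron–Martin theorem and (3.1) give
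$$\int f(\Gamma_su)e^{-\delta\mathcal H(s)/\varepsilon}\,d\nu=\int f\,d\nu.\tag{3.3}$$

**Lemma 3.2.** *Let $\Gamma$ be a move which changes $u$ only in an arc $I$. Suppose that on a set $B$ we have $\delta\mathcal H(s)\le0$ and $\|\partial_s\Gamma_su\|_2\le D$ for all $s$, and $\delta\mathcal H(1)\le-E$. Then, for smooth cylinder functions $f$,*
$$\int_Bf^2\,d\nu\le2e^{-E/\varepsilon}\int f^2\,d\nu+2D^2\int\|\mathbf 1_I\nabla f\|_2^2\,d\nu.$$

*Proof.* On $B$ we have $f(u)^2\le2f(\Gamma_1u)^2+2D^2\int_0^1\|\mathbf 1_I\nabla f(\Gamma_su)\|_2^2\,ds$. Integrate over $B$ and apply (3.3) to each term. ∎

### 3.2 Sparse families of events

Fix $T\geq1$ and let $\Lambda=\mathbb Z\cap[0,L)\subset\mathbb T_L$. For $\gamma\in\Lambda^n$ put $|\gamma|=n+\sum_k\operatorname{dist}(\gamma_k,\gamma_{k+1})$.

**Definition 3.3.** Events $(B_{k,x})_{k\geq1,\,x\in\Lambda}$ are *$\eta$-sparse* if almost surely
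$$\max_{\gamma\in\Lambda^n}\Big(\sum_{k\le n}\mathbf 1_{B_{k,\gamma_k}}-\eta|\gamma|\Big)\le o(n).$$

Under finite unions of families, the parameters $\eta$ add. Replacing $B_{k,x}$ by $\bigcup_{\operatorname{dist}(x,y)\le R}B_{k,y}$ multiplies $\eta$ by at most $1+2R$, since the path can be moved. By the ergodic theorem, events $\{u(kT)\in B\}$ that do not depend on $x$ are $\nu(B)$-sparse.

**Lemma 3.4.** *Let $\delta\in(0,1)$ and $A\geq1$.*

*(a) If, for some filtration, $B_{k,x}\in\mathcal F_k$ and $\mathbf P(B_{k,x}\mid\mathcal F_{k-1})\le\delta$, then the family is $C\sqrt\delta$-sparse.*

*(b) If $B_{k,x}=\{u(kT)\in B_x\}$ and, for all $\Lambda'\subset\Lambda$ and all smooth cylinder functions $f$,*
$$\sum_{x\in\Lambda'}\int_{B_x}f^2\,d\nu\le\delta|\Lambda'|\int f^2\,d\nu+A\,\mathcal E(f),$$
*then the family is $CA\sqrt\delta$-sparse.*

*Proof.* For finite $D\subset\mathbb N\times\Lambda$ with time slices $D_k$, let $B_k=\bigcup_{x\in D_k}B_{k,x}$ and $N_D=\sum_k\mathbf 1_{B_k}$. We claim that
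$$\mathbf Ee^{\beta N_D}\le e^{2\delta|D|},\tag{3.4}$$
with $\beta=1$ in case (a) and $\beta=1/(2A)$ in case (b).

Case (a) follows by successive conditioning. In case (b) the hypothesis extends to the domain of $\mathcal E$. Using $e^{2\beta}-1\le4\beta$, we get in $L^2(\nu)$
$$\|e^{\beta\mathbf 1_{B_k}}\mathcal P_Tf\|^2\le(1+2\delta|D_k|)\|\mathcal P_Tf\|^2+2\mathcal E(\mathcal P_Tf)\le(1+2\delta|D_k|)\|f\|^2.$$
The last step uses the spectral theorem and $(1+2\mu)e^{-2T\mu}\le1$. The Markov property gives (3.4).

Let $M=\lceil\delta^{-1/2}\rceil$. Tile $\mathbb N\times\Lambda$ by rectangles of height $M$ and width between $M$ and $2M$, with a single column if $|\Lambda|<2M$. There are at most $|\Lambda|C^j$ connected unions $D$ of $j$ tiles meeting the first row, and each has $\delta|D|\le Cj$. By (3.4) and the Borel–Cantelli lemma, almost surely all but finitely many of them satisfy $N_D\le C'j/\beta$. Every path $\gamma$ lies in such a union with $j\le C(|\gamma|/M+1)$. ∎

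### 3.3 Defects are sparse

Let $C_0$ be twice the constant in (A.1). Write $Q_y(e)=\int|e'|^2-e\cdot Db(y)e$ for the second variation of $\mathcal H$.

**Lemma 3.5.** *There are an integer $R_0\geq5$, a constant $c_0>0$ and a finite set $\mathsf E\subset C_c^\infty((-R_0,R_0);\mathbb C)$ with the following property. If $y''+b(y)=0$ on $[-R_0,R_0]$, $|y|\le C_0+1$, $|\operatorname{Im}(\bar yy')|\le c_0$ and $\min_{[-4,4]}|y|\le\frac12$, then $Q_y(e)\le-2c_0$ for some $e\in\mathsf E$.*

*Proof.* Suppose not. Let $R_0\to\infty$ and $c_0\to0$, and let $\mathsf E$ exhaust a countable set dense in $H^1(\mathbb R)$. By compactness we obtain a bounded solution on $\mathbb R$ with $Q_y\geq0$, $\operatorname{Im}(\bar yy')=0$ and $\min_{[-4,4]}|y|\le\frac12$.

After a rotation $y$ is real. Also $|y|\le1$, since $|y|$ is strictly convex wherever it exceeds $1$. For a real cut-off $\chi$ on a large scale,
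$$Q_y(i\chi)=\int\chi'^2-(1-y^2)\psi(y^2)\chi^2<0,$$
which is a contradiction. ∎

**Proposition 3.6.** *Uniformly in $L\geq1$ and $T\geq1$, the events*
$$\{u(kT)\text{ is not }\varepsilon^{0.47}\text{-flat on }B(x,\varepsilon^{-3})\}$$
*are $O(\varepsilon^\infty)$-sparse.*

*Proof.* For $L\le\varepsilon^{-3}$ this follows from Lemma 3.1 and the ergodic theorem. So let $L>\varepsilon^{-3}$.

Put $r=\varepsilon^{0.48}$ and $u=u(kT)$. Let $W$ solve $(\partial_t-\Delta)W=\sqrt{2\varepsilon}\,\xi$ on $[kT-1,kT]$, starting from $0$. Fix a smooth probability density $\varphi$ supported in $[-1,1]$. For $R\in\{1,2,4,\dots\}$ set $\varphi_R=R^{-1}\varphi((\cdot-x)/R)$ and $j_R=J_u(\varphi_R)$. Let $R_*$ be the dyadic number in $(L/8,L/4]$.

We list five kinds of defect at $(k,x)$ and show that each is $O(\varepsilon^\infty)$-sparse.

**(D1) Large noise.** *Either $|J_{W(kT)}(\varphi_1)|>r$, or for some dyadic $R$ the supremum of $|W|$ over $[kT-1,kT]\times B(x,4R_0R)$ exceeds $rR^{1/16}$.*

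The current of $W$ is a second-chaos variable of size $O(\varepsilon)$. The second event has probability at most $\sum_RCR\exp(-cr^2R^{1/8}/\varepsilon)$. So Lemma 3.4(a) applies. In the absence of (D1), Appendix A gives
$$|u|\le C_0R^{1/16}\text{ on }B(x,2R_0R)\text{ for all }R,\qquad\|u-W(kT)\|_{C^1(B(x,1))}\le C.\tag{3.5}$$

**(D2) Non-stationarity.** *We have $|u|\le C_0$ on $B(x,2R_0)$, and $|G_{z,d}|>rd^{1/4}$ for some $d\in\{1,\frac12,\frac14,\dots\}$ and $z\in(x+d\mathbb Z)\cap B(x,R_0)$.* Here
$$G_{z,d}=2u(z)-u(z-d)-u(z+d)-d\int\chi\,b(u),\qquad\chi=(1-|\cdot-z|/d)_+.$$

For $\alpha\in\mathbb C$ with $|\alpha|\le1$, adding $\alpha\chi$ to $u$ changes the energy by $d^{-1}(\alpha\cdot G_{z,d}+O(|\alpha|^2))$. So one of the four choices $\alpha\in crd^{1/4}\{\pm1,\pm i\}$ satisfies Lemma 3.2 with $E=c'r^2d^{-1/2}$ and $D^2\le d$. For each $d$ the supports have bounded overlap. Summing over $z$ and $d$, we can apply Lemma 3.4(b) with $A=C/\varepsilon$ and $\delta=O(\varepsilon^\infty)$.

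**(D3) Instability.** *We have $|u|\le C_0$ on $B(x,2R_0)$, and $Q_u(e(\cdot-x))\le-c_0$ for some $e\in\mathsf E$.*

Along $u+se(\cdot-x)$ the energy has second derivative at most $-c_0/2$ for $|s|\le c$. In one of the two directions its first derivative at $0$ is non-positive. So Lemma 3.2 applies with $E$ and $D$ of order one, and Lemma 3.4(b) applies as before.

**(D4) Non-constant current.** *For some dyadic $R<R_*$, we have $|u|\le C_0R^{1/16}$ on $B(x,2R)$ and $|j_R-j_{2R}|>rR^{-1/8}$.*

Let $\phi$ be the primitive of $\varphi_R-\varphi_{2R}$ supported in $B(x,2R)$. Then $|\phi|\le1$ and $\int\phi'^2|u|^2\le m:=CR^{-7/8}$. Use the rotation move with angle $\pm rR^{-1/8}m^{-1}\phi$. For one of the signs, Lemma 3.2 holds with $E=cr^2R^{5/8}$ and $D^2\le CR^3$. The supports overlap $O(R)$ times. Applying Lemma 3.4(b) to each $R$ separately gives a total sparseness parameter
$$\sum_RC\varepsilon^{-1}R^4\exp(-cr^2R^{5/8}/\varepsilon)=O(\varepsilon^\infty).$$

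**(D5) Global current.** *At some site $x'\in\Lambda$, we have $|u|\le C_0R_*^{1/16}$ on $B(x',R_*)$ and the current $j_{R_*}$ centred at $x'$ exceeds $r$ in absolute value.*

This event does not depend on $x$. By (3.2) its probability is at most $CL\exp(-cr^2L^{7/8}/\varepsilon)=O(\varepsilon^\infty)$.

It remains to show that $u$ is flat on $B(x_0,\varepsilon^{-3})$ if there is no defect within distance $2\varepsilon^{-3}$ of $x_0$. Let $x$ be a site without a defect. By (3.5) the size conditions in (D2)–(D5) hold at $x$. Summing over $R$ in (D4) and using (D5) gives $|j_1|\le Cr$.

Let $v''=-b(u)$ near $x$. Then $-G_{z,d}$ is the second difference of $u-v$ at $z$ with step $d$. By the Faber–Schauder expansion, the affine part of $v$ can be chosen so that $|u-v|\le Cr$ on $B(x,R_0)$. Then $v''+b(v)=O(r)$. Gronwall's lemma provides an exact solution of $y''+b(y)=0$, bounded in $C^2$, with $|u-y|\le Cr$ on $B(x,R_0)$.

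The quantity $j=\operatorname{Im}(\bar yy')$ is constant. Write $u=W(kT)+\tilde v$. By (3.5) and (D1), $\tilde v$ is bounded in $C^1(B(x,1))$, while $W(kT)$, $\tilde v-y$ and $J_{W(kT)}(\varphi_1)$ are $O(r)$. Integration by parts gives
$$j=J_y(\varphi_1)=J_{\tilde v}(\varphi_1)+O(r)=j_1+O(r)=O(r).$$

Lemma 3.5 and the absence of (D3) now imply $\varrho:=|y|>\frac12$ on $B(x,4)$. On this interval $(\arg y)'=j/\varrho^2=O(r)$ and
$$(\varrho-1)''=\varrho(1+\varrho)\psi(\varrho^2)\,(\varrho-1)+O(r^2).$$
The coefficient of $\varrho-1$ is bounded below. By the maximum principle there is $c_1<1$ such that
$$\big||u(z)|-1\big|\le c_1\sup_{B(z,2)}\big||u|-1\big|+Cr,\qquad z\in B(x,1).$$
Iterating this $\lfloor\varepsilon^{-3}/4\rfloor$ times shows that $u$ is $Cr$-flat on $B(x_0,\varepsilon^{-3})$. ∎

## 4 Estimates on the top Lyapunov exponent

For Theorem 1.1(i) it suffices to consider sequences $\varepsilon\to0$, $L\geq1$ with $\varepsilon L\to\ell\in[0,\infty]$, and to show that
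$$\limsup\ \lambda_{\rm top}\big/(\varepsilon/L+\varepsilon^2/12)\le-1.\tag{4.1}$$

### 4.1 The upper bound for $\ell<\infty$

Fix $t>0$ and take $T=tL/\varepsilon$ and $I=\mathbb T_L$. By Lemma 3.1, $u(0)$ is $\varepsilon^{0.46}$-flat with probability $1-O(\varepsilon^\infty)$. On this event we apply Theorem 2.3, and on the exceptional events we use (1.3). After rescaling, $Z_T$ is the operator $Z_t^{\varepsilon L}$ of Appendix B. By (1.4), for every $\delta>0$,
$$\limsup\,T\lambda_{\rm top}\le\limsup F(T)\le\mathbf E\log(\delta+\|Z_t^\ell\|).$$
Let $\delta\to0$ and then $t\to\infty$. By (B.1) we obtain $\limsup\,(L/\varepsilon)\lambda_{\rm top}\le-1-\ell/12$, which is (4.1).

### 4.2 The upper bound for $\ell=\infty$

Fix $\eta\in(0,1)$. By (B.2) there are $\alpha\in(0,1)$ and $t\geq1$ such that
$$\sum_{j\in\mathbb Z}\mathbf E\|\mathbf 1_{[j,j+1]}Z_t^{\mathbb R}\mathbf 1_{[0,1]}\|^\alpha<e^{-\alpha t(1-\eta)/12}.\tag{4.2}$$
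Put $T=t\varepsilon^{-2}$. Divide $\mathbb T_L$ into $\lfloor\varepsilon L\rfloor$ equal arcs $I_i$, and choose $x_i\in I_i\cap\Lambda$. Let $d=d(i,j)$ be the cyclic distance of the indices, and set
$$A_k(i,j)=\|\mathbf 1_{I_j}\Phi_{kT,(k+1)T}\mathbf 1_{I_i}\|.$$
By (1.3) and the Gaussian off-diagonal bound for $P_T$,
$$A_k(i,j)\le e^{C_*T-(d-1)_+^2/(4t)}\le e^{(C_*+1)T-d}.\tag{4.3}$$

*Step 1: good blocks.* Let $L_1=\varepsilon^{-3}$, and suppose that $u(kT)$ is $\varepsilon^{0.47}$-flat on $B(x_i,L_1)$. If $L\le L_1$, put $\tilde u=u$. Otherwise glue the ends of $B(x_i,L_1/2)$ to form a circle, and let $\tilde u$ solve (1.1) on it from time $kT$, with the same noise. Its initial value equals $u(kT)$ on $B(x_i,L_1/4)$. On the rest of the circle we interpolate modulus and argument linearly, changing the argument by at most $\pi$. This initial value is $\varepsilon^{0.46}$-flat.

Call $(k,i)$ *good* if $u(kT)$ is flat as above and the event $\mathcal G$ of Theorem 2.3 occurs for $\tilde u$. By Proposition 3.6 and Lemma 3.4(a), the bad pairs $(k,x_i)$ are $O(\varepsilon^\infty)$-sparse.

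*Step 2: localisation.* Let $(k,i)$ be good and $L>L_1$, and measure time from $kT$. On $B(x_i,L_1/4)$ the function $f=|u-\tilde u|$ starts from $0$ and satisfies $(\partial_s-\Delta)f\le C_*f-cf^3$. By Appendix A, $f\le C$ on $B(x_i,L_1/4-1)$. Compare $f$ with
$$Ce^{(C_*+1)s}\cosh(x-x_i)/\cosh(L_1/4-1).$$
Since $T=o(L_1)$, this gives $f\le e^{-cL_1}$ on $B(x_i,L_1/8)$.

Now start both linearised equations from the same unit vector supported in $I_i$. By (1.3), both solutions are $O(e^{-cL_1})$ at the endpoints of $B(x_i,L_1/8)$. Inside, their potentials differ by $O(e^{-cL_1})$. By the maximum principle the solutions differ by $O(e^{-c'L_1})$ on this interval.

For arcs not contained in this interval we use the first bound in (4.3). Thus, for all $L$, Theorem 2.3 gives on good pairs
$$A_k(i,j)\le\|\mathbf 1_{I_j}Z_T\mathbf 1_{I_i}\|+e^{-d}\,Y_{k,i},\qquad\mathbf E[Y_{k,i}^2\mid\mathcal F_{kT}]\lesssim\varepsilon^{1/2}.\tag{4.4}$$
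Here $Z_T$ is a propagator of (1.2) on a circle of length $L\wedge L_1$, independent of the past $\mathcal F_{kT}$. For $L>L_1$, the first term is omitted unless $I_j\subset B(x_i,L_1/8)$. It is $O(e^{-d})$ in $L^2(\Omega)$.

*Step 3: the sum over paths.* Define
$$\tilde A_k(i,j)=e^{\varepsilon(1+d)}\times\begin{cases}A_k(i,j)&\text{if }(k,i)\text{ is good},\\e^{-T-d}&\text{otherwise}.\end{cases}$$
By (4.3), $A_k\le\tilde A_k\exp\big((C_*+2)T\mathbf 1_{\rm bad}-\varepsilon(1+d)\big)$. The path $\gamma_k=x_{i_k}$ satisfies $|\gamma|\le C\varepsilon^{-1}\sum_k(1+d(i_k,i_{k+1}))$. Sparseness therefore gives, almost surely,
$$\|\Phi_{T,(n+1)T}\|\le\sum_{i_1,\dots,i_{n+1}}\prod_{k=1}^nA_k(i_k,i_{k+1})\le e^{o(n)}\,\Sigma_n,\qquad\Sigma_n=\sum_{i_1,\dots,i_{n+1}}\prod_{k=1}^n\tilde A_k(i_k,i_{k+1}).$$

After rescaling space by $\varepsilon$ and time by $\varepsilon^2$, the norms $\|\mathbf 1_{I_j}Z_T\mathbf 1_{I_i}\|$ converge in law to those in (4.2). By (4.4) and dominated convergence, eventually
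$$\mathbf E\Big[\sum_j\tilde A_k(i,j)^\alpha\ \Big|\ \mathcal F_{kT}\Big]\le e^{-\alpha t(1-\eta)/12}\qquad\text{for all }k,i.$$
Since $x\mapsto x^\alpha$ is subadditive, $\mathbf E\Sigma_n^\alpha\le\varepsilon L\,e^{-n\alpha t(1-\eta)/12}$. Markov's inequality and the Borel–Cantelli lemma give $\lambda_{\rm top}\le-(1-\eta)\varepsilon^2/12$. This proves (4.1), and hence Theorem 1.1(i). ∎

### 4.3 The lower bound

In this subsection $L=\ell/\varepsilon$, and constants may depend on $\ell$. Let $\Pi_K$ be the projection onto the Fourier modes of index at most $K$.

**Lemma 4.1.** *Suppose $|Db(u)|\le M$ on $[s,t]\times\mathbb T_L$ with $M\geq1$, and let $K=\lceil ML^2\rceil$. Then $\Phi=\Phi_{s,t}$ satisfies $\|\Phi\|\geq e^{-CM^2L^2(t-s)}$. Each of $\Phi\Phi^*$ and $\Phi^*\Phi$ has a top unit eigenvector $h$ with $\|\Pi_Kh\|_2^2\geq\frac12$.*

*Proof.* Let $\mu_k=(2\pi k/L)^2$, so that $\mu_{K+1}-\mu_K\geq2M$. Along the linearised equation, $D=\|\Pi_Kh\|_2^2-\|(1-\Pi_K)h\|_2^2$ satisfies
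$$\tfrac12D'\geq-\mu_K\|\Pi_Kh\|_2^2+\mu_{K+1}\|(1-\Pi_K)h\|_2^2-M\|h\|_2^2\geq-(\mu_K+M)D.$$
This gives the lower bound and shows that $\Phi$ preserves the closed cone $\{D\geq0\}$. So does $\Phi^*$, which is the propagator for the time-reversed potential. The cone has non-empty interior. Power iteration from a generic point of the cone therefore converges to a top eigenvector in it. ∎

Together with (1.3) and Appendix A, the lemma gives
$$\mathbf E\big(\log\|\Phi_{0,t}\|\big)^2\le(Lt)^C\qquad(t\geq2).\tag{4.5}$$

**Proposition 4.2.** *There is $C_1\geq3$ such that for small $\varepsilon$ and $t\geq\varepsilon^{-2C_1}$, with $N=t^{1/(2C_1)}$ and $\tau=N^3$,*
$$F(2t+\tau)\geq2F(t)-2\sqrt t.$$

*Proof.* Below, the exponents $C$ change from line to line but do not depend on $C_1$. Let $\mathcal K$ be the event that the $C^{1/5}$ norm of $u$ on $[0,2t+\tau]\times\mathbb T_L$ is at most $N$. By Appendix A, $\mathbf P(\mathcal K^c)=O(N^{-\infty})$.

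Let $h$ and $h'$ be top unit eigenvectors of $\Phi_{0,t}\Phi_{0,t}^*$ and $\Phi_{t+\tau,2t+\tau}^*\Phi_{t+\tau,2t+\tau}$. Choose them as measurable functions of the path outside $(t,t+\tau)$, and as in Lemma 4.1 with $M=N^C$ whenever $|u|\le N$ there. For a path $v$, let $\Phi[v]$ be the propagator on $[t,t+\tau]$ with potential $Db(v)$, and put $f[v]=\langle h',\Phi[v]h\rangle$. Then
$$\|\Phi_{0,2t+\tau}\|\geq\|\Phi_{0,t}\|\,\|\Phi_{t+\tau,2t+\tau}\|\,|f[u]|.$$
By (4.5) and the Cauchy–Schwarz inequality, it suffices to prove
$$\mathbf P\big(\mathcal K,\ |f[u]|\le e^{-\sqrt t}\big)\le e^{-N}.\tag{4.6}$$

*Step 1: a path $v$ with $|f[v]|\geq N^{-C}$.* On $\mathcal K$ there are $\alpha\in\{1,i\}$ and a real trigonometric mode $\chi$, with $-\Delta\chi=\mu\chi$ and $\mu\le N^C$, such that $|\langle h,\alpha\chi\rangle|\geq N^{-C}$. If $|v|=1$, then $Db(v)=-2v\otimes v$. Evolve $h$ for unit time with $v=\alpha e^{i\beta\chi}$, and call the result $h_1$. First order perturbation theory in $\beta$ gives
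$$\langle h_1,i\alpha\rangle=\langle h,i\alpha\rangle-2\beta\langle h,\alpha\chi\rangle\int_0^1e^{-(2+\mu)s}ds+O(\beta^2\sqrt L).$$
Take $|\beta|$ to be a large negative power of $N$ and choose its sign suitably. Then $|\langle h_1,i\alpha\rangle|\geq N^{-C}$. Construct $\alpha'$ and $h_1'$ from $h'$ in the same way, using the last unit of time in $[t,t+\tau]$.

In between, let $v$ take the constant values $\alpha$, $e^{i\pi/4}$, $\alpha'$ for equal times. Since $\tau\gtrsim NL^2$, each of these three propagators is within $e^{-cN}$ of the orthogonal projection onto the constant $iv$. Hence
$$f[v]=(2L)^{-1}\langle h_1,i\alpha\rangle\langle h_1',i\alpha'\rangle+O(e^{-cN}),$$
as required.

*Step 2: finitely many controls.* Since $Db(v)\le0$, Duhamel's formula gives
$$\|\Phi[\tilde v]-\Phi[v]\|\le\exp\Big(\int_t^{t+\tau}\|Db(\tilde v)-Db(v)\|_\infty\,ds\Big)-1.$$
Mollify $v-u$ and cut it off in time on a scale $N^{-C}$. This produces $e$, compactly supported in $(t,t+\tau)\times\mathbb T_L$, with $\|e\|_{C^2}\le N^C$ and $|f[u+e]|\geq N^{-C}$. By the same stability bound, $e$ can be taken from a deterministic $N^{-C}$-net of such functions in the supremum norm. The net has at most $\exp(N^C)$ elements.

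*Step 3: anti-concentration.* Fix $e$ in the net. Let $\mathcal A$ be the set of paths with
$$\sup|u|\le N,\qquad|f[u]|\le e^{-\sqrt t},\qquad|f[u+e]|\geq N^{-C}.$$
Adding $se$ to $u$ changes neither $h$ nor $h'$. The function $s\mapsto f[u+se]$ is entire, because $Db$ is polynomial. If $u+se\in\mathcal A$ for some $s\in[0,1]$, then this function is bounded by $\exp(N^C)$ on $\{|s|\le20\}$, and it has modulus at least $N^{-C}$ at a point of $[1,2]$. Cartan's estimate [Le96, Lecture 11] gives
$$\operatorname{Leb}\{s\in[0,1]:u+se\in\mathcal A\}\le C\exp(-\sqrt t\,N^{-C}).$$

The path $u+se$ solves (1.1) with the additional drift $s(\partial_t-\Delta)e+b(u)-b(u+se)$. This drift is bounded by $N^C$ until $|u+se|$ reaches $2N$. Girsanov's theorem up to that time and the Cauchy–Schwarz inequality give
$$\mathbf P(u\in\mathcal A)^2\le\exp(N^C)\,\mathbf P(u+se\in\mathcal A).$$
Integrate in $s$ and sum over the net. The probability in (4.6) is then at most $\exp(N^C-N^{C_1-C})$, which suffices for large $C_1$. ∎

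**Proof of Theorem 1.1(ii).** Only the lower bound remains. Let $T=L/\varepsilon$, $n=\lceil\varepsilon^{-2C_1}\rceil$ and $\delta=\varepsilon^{1/100}$, and normalise Lebesgue measure on $\mathbb T_L$ to mass one. Apply Lemma 3.1, Theorem 2.3 with large $m$, and the kernel bounds of Appendix B. With probability $1-O(\varepsilon^\infty)$, for all $k<n$,
$$\Phi_{kT,(k+1)T}=\mathcal T_{k+1}Z_k\mathcal T_k^*+E_k,\qquad\|E_k\|\le\delta^{20},\qquad\delta\le Z_k(x,y)\le\delta^{-1}.$$
Here $\mathcal T_k=\mathcal T_{u(kT)}$ and the $Z_k$ are independent copies of $Z_1^\ell$. (On a block where $u(kT)$ is not flat, take $\tilde\xi=\xi_1$.)

Write $h_k=\Phi_{0,kT}\mathcal T_01=\mathcal T_kf_k+e_k$, where
$$f_0=1,\quad e_0=0,\quad f_{k+1}=Z_k(f_k+\mathcal T_k^*e_k),\quad e_{k+1}=E_kh_k.$$
We claim that $f_k>0$, $\|f_k\|_2\le3\delta^{-2}\|f_k\|_1$ and $\|e_k\|_2\le\delta^{10}\|f_k\|_1$.

If this holds for $k$, the kernel bounds give $|f_{k+1}-Z_kf_k|\le\delta^8Z_kf_k$ pointwise. This implies the first two assertions for $k+1$, and also $\|f_{k+1}\|_1\geq\frac\delta2\|f_k\|_1$. Hence $\|e_{k+1}\|_2\le8\delta^{17}\|f_{k+1}\|_1$, which closes the induction.

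Thus $\|\Phi_{0,nT}\|\geq\frac12(1-\delta^8)^n\|Z_{n-1}\cdots Z_01\|_1$. By (B.1), and by (4.5) on the exceptional event,
$$F(t_0)\geq-a_0t_0,\qquad t_0=nT,\qquad a_0=\varepsilon^2\big(\tfrac1\ell+\tfrac1{12}+o(1)\big).$$

Finally let $t_{j+1}=2t_j+\tau(t_j)$ and $a_{j+1}=a_j+t_j^{-1/2}$. Proposition 4.2 gives $F(t_j)\geq-a_jt_j$ for all $j$. Therefore $\lambda_{\rm top}\geq-a_0-4t_0^{-1/2}$, and $t_0^{-1/2}=o(\varepsilon^2)$. ∎

## 5 Synchronisation by noise

We use the following implication, established in [GT24, Section 4] on the basis of [FGS17]. For the equation $(\partial_t-\kappa\Delta)u=-\nabla V(u)+\sqrt{2\varepsilon'}\,\xi$ on the unit circle, with the sombrero potential and arbitrary $\kappa>0$ and $\varepsilon'\in(0,1]$, a negative top Lyapunov exponent implies synchronisation. The restrictions on $\kappa$ and on the number of components in that paper enter only through the sign of the exponent.

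**Proof of Theorem 1.2.** The field $u(t,Lx)$ solves this equation with $\kappa=L^{-2}$ and $\varepsilon'=\varepsilon/L$, and it has the same top Lyapunov exponent as $u$. By Theorem 1.1(i) with $\eta=\frac12$, the exponent is negative for all $\varepsilon\le\varepsilon_0$ and $L\geq1$. ∎

## Appendix A. Estimates in the supremum norm

Let $f\geq0$ be continuous on $[0,T]\times B(x,2)$, with $(\partial_t-\Delta)f\le-cf^3$ wherever $f>M$. Comparison with a supersolution gives
$$f(t,y)\le M+C\big(t^{-1/2}+(2+x-y)^{-1}+(2-x+y)^{-1}\big).$$
The term $t^{-1/2}$ can be dropped if $f(0)=0$. The same holds on intervals of any other fixed length.

Let $W$ solve $(\partial_t-\Delta)W=\sqrt{2\varepsilon}\,\xi$ with $W(0)=0$. By Kato's inequality, the bound applies to $f=|u-W|$ with $M=C(1+\sup|W|)$. So, for any initial condition,
$$\sup_{[1/2,1]\times B(x,1)}|u|\le C\Big(1+\sup_{[0,1]\times B(x,2)}|W|\Big).\tag{A.1}$$
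Interior parabolic estimates then bound the spatial $C^1$ norm and the space-time $C^{1/5}$ norm of $u-W$ on $[\frac34,1]\times B(x,1)$ by a polynomial in $\sup_{[0,1]\times B(x,3)}|W|$. In particular, the $C^{1/5}$ norm of the stationary solution on a unit box has all moments bounded, uniformly in $\varepsilon\le1\le L$.

## Appendix B. The stochastic heat equation

**On a circle.** Let $Z_t^\ell$ be the propagator of $\partial_tZ=\ell^{-1}\Delta Z+\sqrt2Z\tilde\xi$ on the unit circle. This is (1.2) with $\ell=\varepsilon L$, space measured in units of $L$ and time in units of $L/\varepsilon$. Let $Z_t^0$ be $e^{\sqrt2B_t-t}$ times the projection onto constants, where $B_t=\int_0^t\!\int\tilde\xi$. By dominated convergence in the chaos expansion, $\ell\mapsto Z_t^\ell$ is continuous on $[0,\infty)$ in mean square Hilbert–Schmidt norm.

For $\ell>0$, the supremum of the kernel of $Z_1^\ell$ and the reciprocal of its infimum have all moments [GK, Section 4]. For $\partial_tZ=\frac12\Delta Z+\beta Z\tilde\xi$ on a circle of length $L$, the expected logarithm of the total mass grows at the rate $-\beta^2/(2L)-\beta^4/24$ [BGK22, Proposition 4.1]. Rescaling, and using the kernel bounds in the first and last unit of time, we obtain
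$$\lim_{t\to\infty}t^{-1}\mathbf E\log\|Z_t^\ell\|=\lim_{t\to\infty}t^{-1}\mathbf E\log\|Z_t^\ell1\|_1=-1-\frac\ell{12}.\tag{B.1}$$
For $\ell=0$ this is immediate.

**On the line.** Let $Z_t^{\mathbb R}=Z_{0,t}$ be the propagator of $\partial_tZ=\Delta Z+\sqrt2Z\tilde\xi$ on $\mathbb R$. Its restrictions to bounded intervals are limits of those on long circles, again by the chaos expansion. The kernel $Z_{0,t}(x,y)$ divided by the heat kernel is continuous, strictly positive and stationary in $(x,y)$, and its local suprema are integrable [AJRS22]. By [DT21, Theorem 1.1], $t^{-1}\log\mathbf EZ_{0,t}(0,0)^\alpha\to(\alpha^3-\alpha)/12$ for $\alpha>0$. We deduce, for $\alpha\in(0,1)$,
$$\limsup_{t\to\infty}\frac1t\log\sum_j\mathbf E\|\mathbf 1_{J_j}Z_t^{\mathbb R}\mathbf 1_{J_0}\|^\alpha\le\frac{\alpha^3-\alpha}{12},\qquad J_j=[j,j+1].\tag{B.2}$$

To see this, let $M_{ij}=\iint_{J_i\times J_j}Z_{1,t-1}$. The semigroup property gives
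$$Z_{0,t}(i,j)\geq\inf_{J_i}Z_{t-1,t}(i,\cdot)\ M_{ij}\ \inf_{J_j}Z_{0,1}(\cdot,j),$$
$$\|\mathbf 1_{J_k}Z_{0,t}\mathbf 1_{J_0}\|\le\sum_{i,j}\sup_{J_k\times J_i}Z_{t-1,t}\ M_{ij}\ \sup_{J_j\times J_0}Z_{0,1}.$$
In each product the three factors are independent. The first line yields $\mathbf EM_{ij}^\alpha\le Ce^{-\alpha(i-j)^2/(4t)}\,\mathbf EZ_{0,t}(0,0)^\alpha$. The second then bounds the sum in (B.2) by $C\sqrt t\,\mathbf EZ_{0,t}(0,0)^\alpha$.
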